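\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Perimeter Gap of Cayley Digraphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li and Methuku recently proved that every connected vertex-transitive digraph on $n$ vertices has a directed cycle of length $\Omega(\sqrt n)$, and constructed examples with no directed cycle longer than $11n/12$. Their examples are Cayley digraphs of unbounded girth.

For this class we close the gap between the two bounds. There is an absolute constant $g$ such that every connected Cayley digraph with no directed cycle shorter than $g$ has a directed cycle of length at least $11n/12$. We also find the only source of a linear perimeter gap in this class. For minimal generating sets, as the girth tends to infinity, the longest directed cycle has length $(1-o(1))n$ unless the digraph is cyclically layered with layers of bounded size. No assumption is made on the group or on the degree.
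\end{abstract}

\maketitle

\section{Introduction}

How long a cycle does symmetry force? Lov\'asz asked whether every connected vertex-transitive graph has a Hamiltonian path, and Babai~\cite{Babai} proved that such a graph on $n$ vertices has a cycle of length $\Omega(\sqrt n)$. After a series of improvements, including the nearly linear bound in~\cite{LM2}, Ma and Zhao~\cite{MZ} obtained a linear bound. They also found cycles of length $(1-d^{-1/100})n$ when the degree $d$ is large.

The directed problem began with Rankin's work~\cite{Rankin} on Cayley digraphs, and it behaves differently. Trotter and Erd\H{o}s~\cite{TE} gave non-Hamiltonian examples. Alspach~\cite{Alspach} then asked how large the \emph{perimeter gap}, the number of vertices missed by a longest directed cycle, can be. Buci\'c, Hendrey, Mohar, Steiner and Yepremyan~\cite{BHMSY} showed that it can be logarithmic in $n$, and that there is always a directed cycle of length $\Omega(n^{1/3})$. Both results have since been improved.

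\begin{theorem}[Li and Methuku~\cite{LM}]\label{thm:LM}
For every $m$ there is a connected vertex-transitive digraph on $n=12m$ vertices with perimeter gap at least $n/12$. On the other hand, all connected vertex-transitive digraphs of order $n\ge2$ have circumference $\Omega(\sqrt n)$.
\end{theorem}

The \emph{girth} of a digraph is the length of its shortest directed cycle. The examples in Theorem~\ref{thm:LM} are Cayley digraphs, since $A_4\times\Z_m$ acts regularly on them. Their girth is at least $m$, since all their cycle lengths are divisible by $m$. For Cayley digraphs of large girth, our first result replaces $\Omega(\sqrt n)$ by the exact answer.

\begin{theorem}\label{thm:main}
There is an absolute constant $g$ such that every connected Cayley digraph on $n$ vertices with girth at least $g$ contains a directed cycle of length at least $11n/12$.
\end{theorem}

By Theorem~\ref{thm:LM}, equality holds infinitely often, however large $g$ is. Theorem~\ref{thm:main} follows from a structural statement. Call $\Cay(G,S)$ \emph{cyclically layered} if some homomorphism $G\to\Z_m$ sends every element of $S$ to $1$. Its fibres are the \emph{layers}.

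\begin{theorem}\label{thm:structure}
For every $\varepsilon>0$ there is $g$ with the following property. Let $S$ be a minimal generating set of a group $G$ of order $n$. Suppose that $\Cay(G,S)$ has girth at least $g$ and perimeter gap greater than $\varepsilon n$. Then it is cyclically layered with layers of some size $h$, where $12\le h<1/\varepsilon$, and its perimeter gap is exactly $n/h$. Moreover, the layer containing the identity is a non-nilpotent group.
\end{theorem}

Deleting generators neither decreases the girth nor lengthens a longest cycle. Hence every connected Cayley digraph of large girth has a directed cycle of length $(1-o(1))n$, unless $G$ has a non-nilpotent normal subgroup of bounded order with cyclic quotient. This covers all nilpotent groups and all perfect groups.

These results do not cover vertex-transitive digraphs that are not Cayley digraphs. Nor do they cover small girth, where there are other obstructions, such as Milnor's example with generators of orders two and three (see~\cite{Morris}). We do not compute $g$.

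The proof starts from the directed cycles traced by one generator and merges them with little loss. If each of these cycles is adjacent to many others, we merge them by a hierarchy of local random matchings. Otherwise the group contains large normal cyclic subgroups, and merging becomes a sliding puzzle in the sense of Wilson~\cite{Wilson}.

\subsection{Structure of the paper}
Section~\ref{sec:overview} sketches the argument. Section~\ref{sec:many} treats the first of the two cases above. Section~\ref{sec:puzzle} develops the puzzle, and Section~\ref{sec:few} applies it to the second case and proves both theorems.

\subsection{Notation}
The digraph $\Cay(G,S)$ has an arc from $x$ to $xs$, labelled $s$, for all $x\in G$ and $s\in S$. For $b\in S$, a \emph{wire} is a coset $x\langle b\rangle$, viewed as a directed cycle. The \emph{wire digraph} $W_b$ has the wires as vertices. It has an arc from one wire to another whenever $\Cay(G,S)$ has one. The group $G$ acts transitively on $W_b$. We write $\dist$ for directed distance, while the word ``distance'' refers to the underlying graph. We use the standard fact that a flow with integral net outflows can be rounded up or down on each arc without changing those outflows.

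\section{Proof Overview}\label{sec:overview}

\subsection{Wires with many neighbours}
Every directed cycle of $W_b$ lifts to $\Cay(G,S)$. The lift covers most of a wire if it leaves just before the point where it entered. We therefore mark a random point on each wire and seek a cycle of $W_b$ that enters and leaves most wires near their marks.

We first join the wires into long paths by single arcs. We then join these paths into longer ones, scale by scale, using sparse random families of shortest paths. The use of symmetry to keep random shortest paths apart comes from~\cite{LM2}. Our construction is invariant under $G$ and can be computed with few queries. This forces the unmatched ends to be evenly spread, so that even a greedy matching is nearly perfect. We stop at a scale where the growth of $W_b$ is doubling, and there an Euler tour joins the remaining paths.

\subsection{Wires with few neighbours}
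Here we reduce to the case where a bounded power of $b$ is central, so that adjacent wires run in parallel. We regard position along a wire as time, and a path that follows the wire as a token. An arc to an unused wire is then a move of a sliding puzzle. After giving up a few wires, we arrange many places where two tokens may optionally be exchanged. These exchanges merge all cycles into one.

This fails only if the limiting wire digraph is a line or is finite. A line gives a torus, which we handle with a primitive lattice point. In the finite case, a vacancy can be carried all the way round the digraph at bounded cost unless the digraph is cyclically layered.

\section{Wires with Many Neighbours}\label{sec:many}

\begin{proposition}\label{prop:many}
For every $\varepsilon\in(0,1)$ there is $d_0$ with the following property. If $S$ generates $G$, some $b\in S$ has order at least $d_0$, and $W_b$ has out-degree at least $d_0$, then $\Cay(G,S)$ has perimeter gap at most $\varepsilon|G|$.
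\end{proposition}

In this section $W=W_b$ has vertex set $V$, order $w$ and out-degree $d$, and $m$ is the order of $b$. Let $\beta^+(r)$ be the size of an out-ball, or equivalently an in-ball, of radius $r$ in $W$. Let $\beta(r)$ be the size of a ball in the underlying graph. An absolute constant $\kappa\ge3000$ is fixed in Lemma~\ref{lem:strands}. All implied constants in this section are absolute.

\subsection{A doubling scale and its cells}

\begin{lemma}\label{lem:scale}
There is an absolute integer $K$ such that, for large $d$, there is an integer $\rho$, tending to infinity with $d$, for which
\[
\beta(100\rho)\le K\beta^+(\rho),\qquad \beta(\rho^{2\kappa})\le\rho^K,\qquad \beta^+(r)\ge r^{3\kappa}\quad(K\le r\le\rho).
\]
\end{lemma}

\begin{proof}
We begin with the standard isoperimetric argument (compare~\cite{CSC,BHMSY}). Let $U\subseteq V$ with $|U|\le\beta(s)/2$. Fix $o\in V$ and put $\tilde U=\{x\in G:xo\in U\}$. By averaging, some $t\in G$ that moves $o$ a distance at most $s$ satisfies $|\tilde Ut\setminus\tilde U|\ge|\tilde U|/2$. This $t$ is a product of $s$ elements $a^{\pm1}$ with $\dist(o,ao)\le1$. Since $|\tilde Ua\setminus\tilde U|=|\tilde Ua^{-1}\setminus\tilde U|$, one of these elements has $|\tilde Ua\setminus\tilde U|\ge|\tilde U|/(2s)$. So $U$ has at least $|U|/(2s)$ out-neighbours outside $U$. Hence an out-ball doubles every $2s$ steps until its size reaches $\beta(s)/2$.

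Let $R\ge2$ be the least integer with $\beta(R)\le R^{9\kappa}$, so that $R\ge d^{1/(9\kappa)}$. For large $r\le R$, taking $s=\lfloor\sqrt r\rfloor$ gives $\beta^+(r)\ge s^{9\kappa}/2\ge r^{3\kappa}$.

Put $v_i=\log_2\beta(2^i)$, and let $t_i$ be least with $\beta^+(t_i)\ge\beta(2^i)/2$. With $v_{-1}=t_{-1}=0$, we have $t_i\le t_{i-1}+2^{i+1}(v_i-v_{i-1}+1)$. Hence $\sum_{2^i\le R}t_i/2^i=O(\log R)$. Consider the indices with $R^{1/(4\kappa)}\le2^i\le R^{1/(3\kappa)}$. For a large constant integer $a$, two thirds of them have $t_i\le2^{i+a}$. By telescoping, two thirds of them have $v_{i+a+7}-v_i=O(a)$. Take an index with both properties and set $\rho=2^{i+a}$.
\end{proof}

Put $N=\beta^+(\rho)$. The next proof uses the sampling idea of Croot and Sisask~\cite{CS}.

\begin{lemma}\label{lem:cells}
There is a partition of $V$ into \emph{cells}, each of size $\Theta(N)$ and diameter at most $4\rho$, and a connected Eulerian multidigraph $\mathcal H$ on the cells, with loops allowed and bounded degrees, such that:
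\begin{enumerate}
\item[(a)] if $CC'$ is an arc of $\mathcal H$, then $\dist(x,y)\le13\rho$ for all $x\in C$ and $y\in C'$;
\item[(b)] if $\dist(x,x')\le\rho$, then some cell has a common out-neighbour in $\mathcal H$ with the cell of $x$, and also one with the cell of $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi(x,y)=1/N$ if $\dist(x,y)\le\rho$, and $0$ otherwise. This matrix is doubly stochastic. The vectors $u_x=\sqrt N\,\Pi^2(x,\cdot)$ and $u'_x=\sqrt N\,\Pi^2(\cdot,x)$ have Euclidean norms in $[K^{-1/2},1]$. Put $\sigma(x,y)=\max(\|u_x-u_y\|,\|u'_x-u'_y\|)$, $\xi=1/(10K)$ and $k=16/\xi^2$.

Given $x$, sample $k$ vertices from its out-ball and $k$ from its in-ball, both of radius $\rho$. The mean of $\sqrt N\,\Pi(z,\cdot)$ over the first sample has expected squared distance at most $1/k$ from $u_x$. The second sample approximates $u'_x$ in the same way. So at least $N^{2k}/2$ samples approximate both vectors to within $\xi/2$. Over all $x$, at most $w(KN)^{2k-1}$ samples occur. Hence one sample serves $\Omega(N)$ vertices. By transitivity, every $\sigma$-ball of radius $\xi$ has size $\Omega(N)$.

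Take a maximal set of vertices at mutual $\sigma$-distance greater than $2\xi$, and assign each vertex to a nearest one. The resulting cells have size $\Omega(N)$ and $\sigma$-diameter at most $4\xi$. If $x$ and $y$ lie in one cell, the supports of $u_x$ and $u_y$ meet. So cells have diameter at most $4\rho$ and size $O(N)$.

Write $x\Rightarrow y$ if $\langle u_x,u'_y\rangle=N\Pi^4(x,y)\ge1/K$. Every vertex has a successor and a predecessor under $\Rightarrow$. If $x\Rightarrow y$, then $\dist(x,y)\le4\rho$, and this remains true when one of $x,y$ is moved a $\sigma$-distance of at most $8\xi$. Write $x\leadsto y$ if $x\Rightarrow x_1$ and $y_1\Rightarrow y$ for some $x_1,y_1$ with $\dist(x_1,y_1)\le5\rho$.

Consider the pairs obtained from a pair $x\leadsto y$ by moving each end a $\sigma$-distance of at most $4\xi$. They form a $G$-invariant, hence regular, digraph. Counting its arcs between cells gives a circulation with values $O(N^2)$, supported on pairs of cells as in (a). If $x\leadsto y$, its value on their pair of cells is $\Omega(N^2)$. Scale it so that these values are at least $1$, and round it to obtain $\mathcal H$. The degrees are bounded, since only $O(1)$ cells lie within distance $13\rho$ of a given cell.

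For (b), choose $p\Rightarrow x\Rightarrow y\Rightarrow z$ and $x'\Rightarrow y'\Rightarrow z'$. Then $x\leadsto z$, $p\leadsto z$, $p\leadsto z'$ and $x'\leadsto z'$. Finally, (b) implies that $\mathcal H$ is connected.
\end{proof}

\subsection{Random links}
Let $\Lambda$ be large in terms of $\varepsilon$, and let $d_0$ be large in terms of $\Lambda$. Choose $\theta\in[\varepsilon/10,\varepsilon/5]$ with $\theta m$ an integer. Define $J$ and $\lambda_0,\dots,\lambda_J$ by
\[
\lambda_J=\rho,\qquad\lambda_{j+1}=\lambda_j^{1.01}\quad(1\le j<J),\qquad\Lambda\le\lambda_0=\lambda_1<\Lambda^{1.01}.
\]
Put $\delta_0=1$ and $\delta_j=\lambda_j^{-100}$ for $j\ge1$. All the random choices below are independent.

A \emph{node} is a vertex of $W$ together with a type. \emph{Base} nodes are always present, and count as both $0$-entries and $0$-exits. For $1\le j\le J$, each \emph{$j$-entry} and each \emph{$j$-exit} is present with probability $\delta_j$. Each \emph{junction} and each \emph{relay} is present with probability $\rho^{-95}$. The \emph{top} nodes are the $J$-entries, $J$-exits, junctions and relays. Every node receives a uniform label in $[0,1]$ and an \emph{anchor}, which is a uniform vertex of its wire.

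For $j<J$, a \emph{$j$-pair} is a pair $(x,y)$ of distinct nodes in which $x$ is a $j$-exit or a $(j+1)$-entry, and $y$ is a $j$-entry or a $(j+1)$-exit. We require $\dist(x,y)=1$ if $j=0$, and $\dist(x,y)\le\lambda_j$ otherwise. A \emph{$J$-pair} is a pair of distinct top nodes with $\dist(x,y)\le13\rho$.

For $j\ge1$, the \emph{routes} of a $j$-pair are the shortest directed paths from $x$ to $y$ in $W$. For $j=0$, they are the arcs of $\Cay(G,S)$ from the first wire to the second, viewed as one-arc paths of $W$. Put
\[
q_0=\lambda_0^{500}/d,\qquad q_j=\lambda_j^{110}/\beta^+(\lambda_j)\quad(j\ge1).
\]
Each route of a $j$-pair becomes a \emph{proposal} of level $j$ with probability $q_j$ divided by the number of routes of that pair. Each proposal receives a uniform \emph{rank} in $[0,1]$.

A \emph{$j$-link} is a proposal of level $j$ whose end nodes are both present. For $j=0$ we also require that its tail is among the $\theta m$ vertices before the anchor of $x$, and that its head is among the $\theta m$ vertices starting at the anchor of $y$. There are no levels above $J$.

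By transitivity, for $j\ge1$ a given vertex lies in expectation on at most $\lambda_j^{112}$ proposals of level $j$ and at most $\lambda_j^{-78}$ $j$-links. As $1.347<1.01^{30}<1.35$, for every $j\ge0$ it lies in expectation on at most $\lambda_j^{501}$ proposals of level at most $j+30$. Call the vertex \emph{$j$-crowded} if it lies on more than $\lambda_j^{502}$ of them. By Chernoff's bound this has probability at most $e^{-\lambda_j}$, even given any one proposal.

A $j$-link is \emph{blocked} if it contains a $j$-crowded vertex. For $j\ge1$, it is also blocked if it meets a link of level in $[j,j+30]$ with which it shares no end node. Links with no common end node occur independently. So for $j\ge1$, a given $j$-link is blocked with conditional probability $O(\lambda_j^{-77})$. The expected number of $j$-links is at most $4\lambda_j^{-90}w$ for $1\le j<J$, and at most $4\lambda_0^{500}w$ for $j=0$. It follows that
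\begin{equation}\label{eq:blocked}
\E(\text{number of blocked $j$-links})\le\delta_jw/2\qquad(0\le j<J).
\end{equation}

A \emph{$j$-query} at a vertex reveals the nodes there, with their labels and anchors, and the proposals of level at most $j+30$ through it, with their ranks. A $G$-equivariant family $(\Phi_v)_{v\in V}$ of random objects is \emph{$j$-local} if $\Phi_v$ can be found by at most $\lambda_j^\kappa$ adaptive $j$-queries. The first query must be at $v$, and each later one must be on a proposal already revealed.

\begin{lemma}\label{lem:conc}
Let $(\Phi_v)$ be $j$-local, let $\lambda=\lambda_j$, and let $U\subseteq V$ have size at least $\lambda^{3\kappa-1}$. For $v\in U$ let $f(v)\in[0,1]$ be a function of $v$ and $\Phi_v$. With probability at least $1-e^{-\lambda}$, the average of $f$ over $U$ is within $\lambda^{-500}$ of its expectation.
\end{lemma}

\begin{proof}
The \emph{footprint} of a sequence of queries consists of the queried vertices and the vertices of the revealed proposals. Given the past, the number of new proposals found by a query is a sum of independent indicators with mean at most $\lambda^{501}$. Each of these proposals has at most $\lambda^2$ vertices. So the footprint of $t$ queries has size at most $t\lambda^{504}$, both in expectation and with probability at least $1-e^{-t}$.

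Fix a vertex $o$ and a procedure that finds $\Phi_o$. Put $k=\lceil\lambda^{1002}\rceil$. Choose $x_1,\dots,x_k\in G$ independently and uniformly subject to $x_io\in U$, and run the translates of the procedure by these elements in turn.

Condition on the first $i-1$ runs, and let $Z$ be their footprint. Resample every variable they exposed, including those found to be absent. The new outcome has the original distribution. The $i$th run gives the same answers in both outcomes, unless its footprint in the new outcome meets $Z$. For a uniform element of $G$, that footprint contains a given vertex with probability at most $\lambda^{\kappa+504}/w$. For $x_i$, the probability is therefore at most $\lambda^{\kappa+504}/|U|$. Thus the conditional expectation of $f(x_io)$ is within $|Z|\lambda^{\kappa+504}/|U|$ of the expected average.

With probability at least $1-e^{-k}$ we always have $|Z|\le k\lambda^{\kappa+504}$, and then this error is less than $\lambda^{-500}/3$. By Azuma's inequality, the mean of the values $f(x_io)$ is within $\lambda^{-500}/3$ of the mean of their conditional expectations. By Hoeffding's inequality, it is within the same distance of the average of $f$ over $U$. Each of these two statements fails with probability at most $2e^{-\lambda^2/18}$.
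\end{proof}

\subsection{Long strands from greedy matchings}
Given randomly ranked edges, the greedy matching can be computed recursively. To decide an edge, examine the adjacent edges of smaller rank in increasing order, and stop as soon as one of them is found to be in the matching. Yoshida, Yamamoto and Ito~\cite{YYI} analysed this procedure for independent sets. On a graph with $n'$ vertices and $m'$ edges, the expected number of calls, averaged over the starting vertex, is at most $1+m'/n'$. Applied to a line graph, this gives at most $1+\Delta$ calls per edge on average when the maximum degree is $\Delta$.

We now define \emph{$j$-strands}. They are node-disjoint sequences of nodes joined by links, each beginning at a $j$-entry and ending at a $j$-exit. Let $s_jw$ be their expected number. A $0$-strand is a base node whose vertex is not $0$-crowded and lies on no link of level in $[1,30]$.

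Given the $j$-strands, with $j<J$, put $M_j=\lfloor s_j/\delta_{j+1}\rfloor$. Using the label of its first node, give each $j$-strand each of the colours $1,\dots,M_j$ with probability $\delta_{j+1}/s_j$, and otherwise no colour. Define sets of nodes as follows.
\begin{itemize}
\item $X_0$ consists of the present $(j+1)$-entries, and $Y_{M_j}$ of the present $(j+1)$-exits.
\item For $1\le i\le M_j$, the sets $Y_{i-1}$ and $X_i$ consist of the first and the last nodes, respectively, of the strands of colour $i$.
\end{itemize}
Each set has expected size $\delta_{j+1}w$.

For each $i$, form the greedy matching in the bipartite multigraph of unblocked $j$-links from $X_i$ to $Y_i$. Keep only those matching edges that are decided within $\lambda_j^{2000}$ calls. These edges join the coloured strands into chains. A chain that runs from $X_0$ to $Y_{M_j}$ is a \emph{$(j+1)$-strand}, provided that none of its vertices is $(j+1)$-crowded or lies on a $(j+31)$-link.

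The definitions give the following property by induction on $j$.
\begin{enumerate}
\item[(D)] A link of level $k\ge1$ in a $j$-strand meets no link of level in $[k,j+30]$, except those with which it shares an end node. A base node of a $j$-strand lies on no link of level in $[1,j+30]$.
\end{enumerate}

\begin{lemma}\label{lem:strands}
There is an absolute $\kappa$ such that, for every $j$, the $j$-strands with an end at $v$ form a $j$-local family, and so do the links of $j$-strands that start at $v$. Moreover, $s_j\ge(1-1/\lambda_j)\delta_j$.
\end{lemma}

\begin{proof}
Suppose $Q_j$ queries suffice to find the $j$-strand, if any, with a given end node. A vertex that is not $j$-crowded lies on $\lambda_j^{O(1)}$ relevant proposals, and all $j$-links through a $j$-crowded vertex are blocked. So $\lambda_j^{O(1)}Q_j$ queries list the unblocked links from $X_i$ to $Y_i$ at a given node. The same bound holds for finding the kept matching edge at that node, and for following and checking a whole chain. Thus $Q_0=\lambda_0^{O(1)}$ and $Q_{j+1}\le\lambda_j^{O(1)}Q_j$. Since $\lambda_0\cdots\lambda_j\le\lambda_j^{102}$, we get $Q_j=\lambda_j^{O(1)}$.

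From an inner node of a strand, we first find the shorter strand that it begins or ends. We then follow the matchings to an exit of the next level, and repeat. This also takes polynomially many queries. We fix $\kappa$ to exceed all these exponents, none of which depends on $\kappa$.

The bound on $s_0$ is immediate. Assume the bound for $s_j$, and write $\lambda=\lambda_j$. Fix $i$, and let $X'\subseteq X_i$ and $Y'\subseteq Y_i$ be the sets of unmatched nodes. They have the same expected size, say $aw$, and membership in them is $j$-local. We show that $a$ is small by estimating the number $e(X',Y')$ of $j$-links from $X'$ to $Y'$ in two ways.

The multigraph has maximum degree at most $\lambda^{502}$, and it does not depend on the ranks of the $j$-links. By~\cite{YYI} and Markov's inequality, the expected number of undecided edges is at most $2\lambda^{-1498}$ times the expected number of $j$-links. An edge from $X'$ to $Y'$ equals or is adjacent to an undecided greedy edge. Together with \eqref{eq:blocked}, this gives
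\begin{equation}\label{eq:upper}
\E\,e(X',Y')\le\delta_jw.
\end{equation}

Put $p=500$ if $j=0$, and $p=110$ otherwise. Condition on the present nodes and their anchors. Let $\nu$ be the number of present nodes of the types used in $j$-pairs, so that $\E\nu\le4\delta_jw$. For disjoint sets $X,Y$ of these nodes, $e(X,Y)$ is a sum of independent indicators. Write its mean as $\lambda^p\mu(X,Y)$. Then $\E\exp(\lambda^p\mu(X,Y)/2-e(X,Y))\le1$. Sum this over the at most $3^\nu$ pairs $X,Y$ and apply Jensen's inequality. This gives a bound that holds however $X'$ and $Y'$ depend on the links:
\begin{equation}\label{eq:lower}
\E\,e(X',Y')\ge\tfrac12\lambda^p\,\E\mu(X',Y')-5\delta_jw.
\end{equation}

Suppose $j\ge1$, and let $x\in X'$. Then $\mu(x,Y')$ is the density of $Y'$ in the out-ball of radius $\lambda$ about $x$. For a fixed out-ball this density has expectation $a$, and Lemma~\ref{lem:conc} applies to it.

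Suppose $j=0$. Cut the wire of $x$ into at most $\lambda$ fixed intervals, with lengths between $\theta m/3$ and $\theta m/2$. The $\theta m$ vertices before the anchor contain one such interval $I$. For an out-neighbour $y$, let $f(y)=0$ if $y\notin Y'$. Otherwise let $f(y)$ be the proportion of arcs from the wire of $x$ to that of $y$ whose tail is in $I$ and whose head is admissible for the anchor of $y$. Then $\mu(x,Y')$ is at least the average of $f$. Since $G$ acts transitively on the vertices of $\Cay(G,S)$, for fixed $I$ this average has expectation $a\theta|I|/m\ge a/\lambda$. Apply Lemma~\ref{lem:conc} to each interval.

In both cases $\E\mu(X',Y')\ge(a^2/\lambda-2\lambda^{-500})w$. Now \eqref{eq:upper} and \eqref{eq:lower} give
\[
a^2\le\lambda\,(12\delta_j\lambda^{-p}+2\lambda^{-500}).
\]
As $M_j\le\delta_j/\delta_{j+1}$, it follows that $(M_j+1)a\le\delta_{j+1}\lambda^{-2}$. Each unmatched node stops at most one of the chains that begin in $X_0$. By (D), a vertex lies in at most three complete chains. So the final condition in the definition discards at most $4\lambda_{j+1}^{-105}w$ chains in expectation. Hence $s_{j+1}\ge(1-1/\lambda_{j+1})\delta_{j+1}$.
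\end{proof}

Every $j$-strand has $L_j=M_0\cdots M_{j-1}$ base nodes. Also $M_j\delta_{j+1}\ge s_j-\delta_{j+1}\ge(1-2/\lambda_j)\delta_j$. Therefore
\begin{equation}\label{eq:mass}
L_J\delta_J\ge1-O(1/\Lambda).
\end{equation}

\subsection{Choosing a good outcome}
A present top node is \emph{clean} if its vertex is not $J$-crowded and none of its $J$-links is blocked. It has $O(\rho^{15})$ $J$-links in expectation, so it fails to be clean with conditional probability at most $\rho^{-60}$. A $J$-strand is \emph{final} if both its ends are clean. Let $F(C,C')$ be the number of links of final strands that go from the cell $C$ to the cell $C'$. Put $u=\rho^{-95}N$, so that $q_J=\rho^{15}/u$.

\begin{lemma}\label{lem:good}
Some outcome has the following properties for all cells $C,C'$.
\begin{enumerate}
\item[(G1)] No vertex is $J$-crowded, and $C$ contains at least $\rho^{-95}|C|/2$ clean junctions and at least that many clean relays.
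\item[(G2)] The numbers of final strands beginning in $C$ and ending in $C$ both lie between $(1-3/\rho)\delta_J|C|$ and $2\delta_J|C|$.
\item[(G3)] $|F(C,C')-\E F(C,C')|\le4\rho^{-500}|C|$.
\item[(G4)] If $CC'$ is an arc of $\mathcal H$, then every clean node in $C$ has at least $\rho^{14}$ $J$-links to clean relays in $C'$. Every clean node in $C'$ has at least $\rho^{14}$ from clean relays in $C$.
\item[(G5)] If $CC'$ is an arc of $\mathcal H$, and $X,Y$ are sets of top nodes in $C,C'$, then the number of proposals of level $J$ from $X$ to $Y$ is at most $8q_J|X||Y|+\rho(|X|+|Y|)$. It is positive if $|X|,|Y|\ge u/\rho^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $C$. We first check that the requirements involving $C$ fail with probability at most $\rho^{O(1)}e^{-\rho}$. For (G1)--(G3) this follows from Lemma~\ref{lem:conc} and the bound on crowded vertices. Here we use that, by (D), at most four links of final strands start at one vertex, and that $F(C,C')=0$ for all but $O(1)$ cells $C'$.

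The first bound in (G5) fails for given $X,Y$ with probability at most $e^{-\rho(|X|+|Y|)}$. Given sets of size $t=\lceil u/\rho^2\rceil$ span no proposal with probability at most $e^{-q_Jt(t-1)}$. A union bound suffices in both cases, since $q_Jt\ge\rho^{13}$ and $N\le\rho^K$.

For (G4), fix a top node $x$ in $C$ and delete all proposals of level $J$ with end node $x$. Let $R_x$ be the set of other relays in $C'$ that are now clean. It contains all other originally clean relays in $C'$, so it has size $\Omega(u)$ when (G1) holds for $C'$. It is also independent of the deleted proposals. So, except with probability $\rho^{O(1)}e^{-\rho}$, at least $\rho^{14}$ of the deleted proposals go from $x$ to $R_x$. Now suppose that $x$ is clean and no vertex is $J$-crowded. Then the $J$-links of $x$ block no other $J$-link, so every member of $R_x$ is clean in the original outcome. Incoming links are treated in the same way.

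Each bad event used above depends only on nodes and proposals within distance $\rho^{\kappa+2}$ of its cell. By Lemma~\ref{lem:scale}, it is independent of all but $\rho^{O(1)}$ of the others. The Lov\'asz local lemma completes the proof.
\end{proof}

\subsection{Joining the final strands}
Fix such an outcome. Let $\mathcal N$ be the multidigraph on the cells that has one arc for each walk of length $4K+1$ in $\mathcal H$. Its degrees are bounded. The stationary random walk on $\mathcal H$, suitably scaled, gives a circulation $f_0$ on $\mathcal N$ with all values between $1$ and $O(1)$. Cells with a common out-neighbour in $\mathcal H$ also have one in $\mathcal N$.

\begin{lemma}\label{lem:tour}
The final strands, together with some distinct clean junctions, can be ordered cyclically so that the following holds. Each gap, from the last node $x$ of one item to the first node $y$ of the next, is assigned an arc of $\mathcal N$ from the cell of $x$ to the cell of $y$. Each arc is assigned to $O(\delta_JN)$ gaps.
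\end{lemma}

\begin{proof}
Let $\chi(C)$ be the number of final strands ending in $C$ minus the number beginning there. This is the net inflow of $F$ at $C$. By transitivity $\E\chi(C)=0$, so $\chi$ is also the net inflow of $F-\E F$. By Lemma~\ref{lem:cells}(b), we can reroute each value of $\E F-F$ along a path of length at most four in the underlying graph of $\mathcal N$. By (G3), this gives a signed flow $f_1$ on $\mathcal N$ with net outflow $\chi$ and values $O(\rho^{-500}N)$.

For each final strand, choose an arc of $\mathcal N$ entering its first cell and an arc leaving its last cell. By (G2), the number $f_2(e)$ of times that an arc $e$ is chosen is $O(\delta_JN)$. Add a multiple of $f_0$ to $f_1$ and round. We obtain an integral flow $f$ with net outflow $\chi$ and with $f_2+1\le f=O(\delta_JN)$.

Take $f(e)-f_2(e)$ copies of each arc $e$. For each final strand, add one arc that represents the strand together with its two chosen arcs. The result is connected and Eulerian. An Euler tour visits each cell $O(\delta_JN)=O(u/\rho^5)$ times, so by (G1) we can give each visit its own clean junction.
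\end{proof}

We use Haxell's theorem~\cite{Haxell} in the following form. Let $(\mathcal F_i)_{i\in I}$ be families of sets of size at most $r$. Suppose that for every nonempty $I'\subseteq I$ and every set $Z$ with $|Z|\le2r|I'|$, some member of $\bigcup_{i\in I'}\mathcal F_i$ avoids $Z$. Then we can choose pairwise disjoint sets, one from each family.

\begin{lemma}\label{lem:fill}
The gaps can be filled by paths of $J$-links whose inner nodes form disjoint sets of clean relays.
\end{lemma}

\begin{proof}
For each gap, consider the walks of $J$-links through clean relays that follow its assigned walk in $\mathcal H$. We apply Haxell's theorem to their sets of inner nodes, with $r=4K$. Let $I'$ and $Z$ be as in its hypothesis. Each cell lies on $O(1)$ of the walks that define $\mathcal N$. So for some $t\ge1$, some walk $C_0\cdots C_{4K+1}$ is assigned to $t$ gaps of $I'$ and its cells contain at most $\rho t$ members of $Z$. Note that $t=O(u/\rho^5)$.

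Let $X$ be a set of at least $t/3$ clean nodes in one of these cells. Let $Y$ be the set of clean relays in the next cell that receive a $J$-link from $X$. By (G4) and (G5),
\[
\rho^{14}|X|\le8\rho^{15}|X||Y|/u+\rho(|X|+|Y|).
\]
Hence $|Y|\ge\min\{u/(24\rho),\rho^{12}|X|\}$, and so
\begin{equation}\label{eq:expand}
|Y\setminus Z|\ge\min\{u/\rho^2,\ \rho^{11}|X|\}.
\end{equation}

Take any $t/3$ or more of the $t$ starting nodes. By \eqref{eq:expand}, they reach at least $u/\rho^2$ relays in $C_K$ while avoiding $Z$. Split these starting nodes into $\rho$ nearly equal parts. One part reaches at least $u/\rho^3$ of the relays, and hence at least $u/\rho^2$ relays in the next cell. After $K$ such splittings, a single starting node reaches at least $u/\rho^2$ relays in $C_{2K}$.

So more than $2t/3$ of the starting nodes have this property. By symmetry, more than $2t/3$ of the end nodes are reached from at least $u/\rho^2$ relays in $C_{2K+1}$. Some gap has both properties, and (G5) completes its walk. Thus Haxell's theorem applies. Finally, shorten each chosen walk to a path.
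\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:many}]
We now have a cyclic sequence of distinct nodes, joined by links, that contains every final strand. Its $J$-links are unblocked. Between consecutive $1$-strands it follows a walk made of links of positive level. Different walks of this kind share no node. By (D) they are therefore disjoint, and they avoid the base nodes in the sequence.

Shorten each of these walks to a path. This gives a directed cycle in $W$. By (G2) and \eqref{eq:mass}, it passes through $(1-O(1/\Lambda))w$ base nodes, entering and leaving each by a $0$-link.

Lift this cycle to $\Cay(G,S)$. Use the routes of the $0$-links, choose the other arcs between wires arbitrarily, and travel along each wire from its entry to its exit. The lift contains at least $(1-2\theta)m$ vertices from the wire of each base node used. Its length is therefore at least $(1-\varepsilon)|G|$.
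\end{proof}

\section{A Sliding Puzzle on Digraphs}\label{sec:puzzle}

Let $X$ be a finite strongly connected digraph without loops, possibly with parallel arcs. Tokens occupy distinct vertices, and the other vertices are \emph{vacant}. A \emph{move} slides a token along an arc to a vacant vertex.

Moves against an arc can be simulated. Choose a directed cycle through the arc. Advance every token on this cycle by one full turn, except that the token in question stops one step short. The effect is the reverse move combined with a \emph{full turn} of all tokens on the cycle. In particular, the reachable arrangements depend only on the underlying graph, and the vacancies can be brought to any set of the right size.

\begin{theorem}[Wilson~\cite{Wilson}]\label{thm:wilson}
Suppose the underlying simple graph is $2$-connected and is neither a cycle nor a certain irregular graph on seven vertices. With one vacancy, consider the permutations of the tokens produced by sequences of moves that return the vacancy to its start. They form the alternating group if the graph is bipartite, and the symmetric group otherwise.
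\end{theorem}

With two vacancies, every arrangement on such a graph is reachable (see also~\cite{KMS}). To see this, treat one vacancy as a dummy token. In the bipartite case, exchanging the roles of two vacancies on the same side supplies the odd permutations.

A \emph{fork} centred at $v$ consists of arcs $uv$, $vy$, $vy'$ on four distinct vertices. Suppose $u,v$ are occupied and $y,y'$ are vacant. We may make the moves $vy,uv,vy'$, or instead the moves $vy',uv,vy$. The two versions differ only by exchanging the two tokens. We call the first version a \emph{swap} between these tokens, and keep the second in reserve.

An \emph{abelian cover} of $X$ is given by an abelian group $P$ and an element $p_e\in P$ for each arc $e=xx'$. It has vertex set $V(X)\times P$ and arcs $(x,p)\to(x',p+p_e)$. Tokens, moves and swaps lift to the cover, where they act on all lifts simultaneously. Two tokens are \emph{linked} if they are joined by a chain of swaps.

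\begin{lemma}\label{lem:puzzle}
For all $\Delta,\ell$ there is $C$ with the following property. Suppose $X$ has maximum degree at most $\Delta$, and every vertex is within distance $\ell$ of the centre of a fork. Let $H,H'$ be vertex sets of the same size, which is at least $C$ and at most $|X|-2$. Then some finite sequence of moves and swaps takes the vacancies from $H$ to $H'$ and, in every abelian cover, links any two tokens in the same component.
\end{lemma}

\begin{proof}
First allow exact reverse moves, and consider tokens at adjacent vertices $x,x'$. Some component of $X-\{x,x'\}$ contains at least $C/(2\Delta)$ vacancies. For large $C$, it contains a vertex at distance $\ell+3$ from $\{x,x'\}$. Hence it contains a fork whose centre is at distance at most $2\ell+3$ from $\{x,x'\}$. Move vacancies within this component onto the fork and onto a shortest path to its centre. The two tokens can now walk along the path, one behind the other, take the positions $u$ and $v$, and be swapped. In a cover, this links the lifts that were adjacent along the given edge. Repeating this with simulated reverse moves, we obtain a sequence that links all tokens of $X$ itself.

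It is enough to treat the connected universal abelian cover, with group $P=H_1(X,\Z)$, since every component of an abelian cover is a quotient of it. Once all tokens of $X$ are linked, the classes of linked tokens in this cover correspond to the cosets of a subgroup $P_0\le P$. As $P$ is finitely generated, we may choose the sequence so that $P_0$ is maximal. Then no continuation links two different classes.

We claim that in any continuation, a full turn around a cycle $\gamma$ does not change the partition of the occupied positions into classes. If all tokens of $X$ lie on $\gamma$, the turn acts as a deck transformation, and the claim is clear. It is also clear if none does. Otherwise take a token on $\gamma$ and a token off $\gamma$, and a continuation that links them afresh. Run this continuation with and without a preceding full turn. In the cover, one token off $\gamma$ becomes linked to two lifts of the token on $\gamma$ that differ by $[\gamma]$. Hence $[\gamma]\in P_0$, which proves the claim.

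Thus simulated reverse moves act on the partition in the same way as exact ones. By the first paragraph, adjacent tokens in the cover are always in the same class. More generally, let $p\ne p'$ be tokens of $X$. Suppose that lifts of them are joined by a walk whose inner vertices lie over vacancies or over the position of $p$. Moving $p$ along this walk shows that the two lifts are in the same class. Two lifts of one token that are joined through vacancies are then also in the same class, as we can extend the walk to a nearest other token. Since the cover is connected, there is only one class. Finally, move the vacancies to $H'$.
\end{proof}

\section{Wires with Few Neighbours}\label{sec:few}

Suppose Theorem~\ref{thm:structure} fails for some $\varepsilon\in(0,1)$, and take a sequence of counterexamples $D=\Cay(G,S)$ whose girths tend to infinity. We suppress the index of the sequence and pass to subsequences freely. ``Bounded'' and ``eventually'' refer to this sequence.

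The orders of all generators tend to infinity. So by Proposition~\ref{prop:many}, every $W_b$ has bounded degree. By minimality, $|S|$ is bounded, and we regard $S$ as a fixed alphabet. We may assume that each word is eventually trivial or eventually nontrivial. The eventually trivial words define a limit group $\hat G=\langle S\rangle$, in which no nonempty positive word is trivial.

\subsection{Finding a central generator}
For $b,s\in S$, the orbit of the wire $s\langle b\rangle$ under $\langle b\rangle$ is bounded. So for some fixed $k$, we always have $s^{-1}b^ks\in\langle b\rangle$. A cyclic group has only one subgroup of each order. Hence $\langle b^k\rangle$ is normal in $G$ for every $b\in S$.

\begin{lemma}\label{lem:signs}
After replacing $k$ by a multiple, every $s\in S$ centralises or inverts every $b^k$ with $b\in S$.
\end{lemma}

\begin{proof}
Let $\langle b^k\rangle=\langle z\rangle$ have order $M$, where $z=b^{k'}$ and $k'$ is a bounded divisor of the order of $b$. Write $s^{-1}zs=z^u$.

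Suppose first that $pu\equiv q\pmod M$ for fixed integers $(p,q)\ne(0,0)$. Then $p\ne0$. The commutator $z^{u^k-1}$ lies in the normal subgroup $\langle s^k\rangle$, so it commutes with $s$. Thus $(u-1)(u^k-1)\equiv0$, and hence $(q-p)(q^k-p^k)\equiv0\pmod M$. As $M\to\infty$, we get $q=\pm p$. So $s$ centralises or inverts $z^p$.

Otherwise Weyl's criterion shows that the points $(x/M,ux/M)$ become equidistributed in the torus. Suppose an arc labelled $s$ goes from a wire $U$ to a wire $U'$. Its translates by $\langle z\rangle$ then eventually join every interval of $U$ to every interval of $U'$, among intervals of any fixed relative length. We show that the perimeter gap is $o(n)$, which is a contradiction.

The arcs labelled $s$ induce a regular digraph on the wires. Choose a permutation $\pi$ of the wires such that $U\pi(U)$ is always one of its arcs. Choose one arc from each $\langle z\rangle$-orbit of arcs of $D$ not labelled $b$. We can do this greedily, so that on each wire the ends of the chosen arcs are separated by a fixed proportion of its length. Cut each wire at these ends, and at two evenly spaced points between any two consecutive ends.

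Each chosen arc joins the piece ending at its tail to the piece beginning at its head. We obtain disjoint paths, each made of one or two pieces, that cover $G$. The same number of these paths begin and end on every wire.

Represent a path from $U$ to $U'$ by an arc from $U$ to $\pi(U')$. The resulting digraph on the wires is regular. It is connected, because it contains every arc $U\pi(U)$, and the arc $U\pi(U')$ for every arc $UU'$ of $W_b$. Order the paths along an Euler tour. After trimming an arbitrarily small proportion from their ends, we can join consecutive paths by arcs labelled $s$. This gives the required cycle.
\end{proof}

Enlarge $k$ so that it is even. Arrange also that $s^k\in\langle b\rangle$ in $\hat G$ whenever $s,b\in S$ and some positive power of $s$ lies in $\langle b\rangle$ in $\hat G$. The elements $s^k$ now commute with each other. Let $S^+$ be the set of generators whose $k$th power is central, and put $N=\langle s^k:s\in S^+\rangle\le G$.

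\begin{lemma}\label{lem:word}
Some fixed positive word that contains every generator has its value in $N$. In particular, $S^+\ne\varnothing$.
\end{lemma}

\begin{proof}
For $t\notin S^+$, choose a generator $s$ that inverts $t^k$. Then $s\,t^{k|S|}s^{k-1}=t^{-k|S|}s^k$. Modulo $N$, the product of these positive words over all $t\notin S^+$ is a product of negative powers of the elements $t^k$. Cancel these by appending positive powers, and then append $s^k$ for each $s\in S^+$. The value of the resulting word lies in $N$. It is eventually nontrivial, by the assumption on the girth.
\end{proof}

Fix $b\in S^+$, and let $\hat X$ be the wire digraph of $\hat G$ with respect to $b$. Since $b^k$ is central, $\hat X$ has finite degrees, and $\hat G/\langle b^k\rangle$ acts on it transitively with finite stabilisers. So each vertex has as many in-neighbours as out-neighbours. An infinite connected vertex-transitive digraph with this property either has a fork at every vertex or has a two-way infinite path as its underlying graph. We call the latter a \emph{line}. This leaves three cases.

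\subsection{The limit is infinite and has a fork}
We show that the perimeter gap is less than $\varepsilon n$. Put $A=N\langle b\rangle$, which is an abelian subgroup of $G$. Passing to a subsequence, let $\hat N$ and $\hat A=\hat N\langle b\rangle$ be the subgroups of $\hat G$ formed by the words that eventually lie in $N$ and in $A$, respectively.

Let $Y$ be the multidigraph on $G/A$ with one arc for each $N$-orbit of arcs of $D$ not labelled $b$. Define $\hat Y$ from $\hat G$ in the same way. Balls of any fixed radius in $Y$ and $\hat Y$ are eventually isomorphic. By Lemma~\ref{lem:word}, there is a fixed $\ell$ such that every arc of $\hat Y$ lies on a closed directed walk of length at most $\ell$.

Give $\hat X$ one arc for each orbit of such arcs under $\hat N\cap\langle b\rangle$. Then $\hat A/\langle b\rangle\cong\hat N/(\hat N\cap\langle b\rangle)$ acts freely on $\hat X$, with quotient $\hat Y$. This action commutes with that of $\hat G$. Let $C$ be given by Lemma~\ref{lem:puzzle} for $\ell$ and the degree of $\hat Y$.

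\subsubsection*{The puzzle}
If $\hat Y$ is finite, let both the \emph{core} and the \emph{region} $R$ be $\hat Y$. Otherwise take $r$ large in terms of $C$, $k$ and $\varepsilon$, and let the core be the ball of radius $2r+C$ about $\hat A$. In this case $R$ is a union of closed directed walks of length at most $\ell$, one through each arc that meets the core.

Take a component of the preimage of $R$ in $\hat X$. It is a regular cover of $R$ whose group $B\le\hat A/\langle b\rangle$ is finitely generated. We seek a character $\chi\colon B\to\R/\Z$, of finite order $T$, such that the quotient $X$ of this component by $\ker\chi$ has no loops and has a fork at every vertex over the core.

Choose $\chi$ on the torsion subgroup of $B$, nontrivially if that subgroup is nontrivial, and let $B_1$ be its kernel there. The digraph $\hat X/B_1$ has no loops. Indeed, a loop would give a generator $s\ne b$ with $s\in\hat A$ and $s^k\in\langle b\rangle$. Then eventually $s\in A\le\langle S\setminus\{s\}\rangle$, contrary to minimality.

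Also, $\hat X/B_1$ is not a line. If $B$ is torsion-free, this is our assumption. Otherwise $\hat X/B_1$ has a nontrivial automorphism of finite order that commutes with a transitive group, and a line has no such automorphism. So $\hat X/B_1$ has a fork at every vertex.

Now extend $\chi$ to $B$ by generic rational values, so that it does not vanish on the finitely many elements outside $B_1$ that would create a loop or identify two neighbours. Then $X$ has the required properties. It is strongly connected, being a connected finite cover of $R$. If $\hat Y$ is finite, then $B$ is infinite, and we choose $T$ so large that $|X|\ge10C/\varepsilon$.

Choose coset representatives $x_y$, for $y\in V(R)$, whose wires lie in the chosen component. An arc $e=yy'$ of $R$ then corresponds to arcs $x_ya\to x_{y'}h_ea$, where $h_e$ is fixed and $a$ ranges over a coset of $N$ in $A$. The classes of the elements $h_e$ generate $B$. We may write $V(X)=V(R)\times\Z_T$, where $e$ adds $T\chi(h_e)$ to the second coordinate.

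\subsubsection*{Vacancies}
If $\hat Y$ is finite, we use the puzzle once. Choose a set $H'$ of $C$ vertices of $X$, and put $H=\{(y,j+1):(y,j)\in H'\}$.

If $\hat Y$ is infinite, we use one translate of $R$ centred at each vertex of $Y$. Take a maximal set of vertices of $Y$ at mutual distance greater than $2r$. Around each of them, declare a connected set of $C$ vertices \emph{unused}. The proportion of unused vertices is at most $C/r$. Every translated core contains at least $C$ unused vertices, and cores with adjacent centres share at least two other vertices. For each translate, let $H=H'$ be the set of vertices of $X$ over unused vertices.

In either case Lemma~\ref{lem:puzzle} gives sequences of moves and swaps of some bounded length $L$.

\subsubsection*{Realising the puzzle in $D$}
Choose $\eta>0$ very small, and then choose $\delta\ll\eta/(kL)$. Eventually there is a character $\psi\colon A\to\R/\Z$ such that $\psi(h_e)$ is within $\delta$ of $\chi(h_e)$ for every $e$, and $0<\psi(b)<\delta$. To see this, let $A'\le\hat A$ be generated by $b$ and the $h_e$. As $b$ has infinite order in $\hat G$, these conditions define a nonempty open set of characters of $A'$. The images of $A'$ in $G$ are eventually quotients of $A'$, and each nonidentity element eventually survives in them. So their characters become equidistributed in the dual of $A'$. Take one that lies in the open set, and extend it to $A$.

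For the translate of $R$ by $x\in G$, give the vertex $xx_ya$ the \emph{time} $\psi(a)+\tau_x$, where $\tau_x$ is a constant. Time increases by $\psi(b)$ at each step along a wire. The \emph{windows} are the time intervals $[j/T,j/T+\eta]$. A \emph{passage} over $(y,j)$ is a maximal subpath of a wire in $xx_yA$ whose times lie in the $j$th window.

Each coset of $A$ lies in boundedly many translates of $R$, and their times on it differ by constants. So for small $\eta$ we can choose the $\tau_x$ greedily to make the windows of different translates disjoint. The windows then contain at most $\varepsilon n/10$ vertices in total.

Along a wire, arcs of type $e$ recur at intervals of at most $k$ steps. They all lead to the same wire, and they shift time by $\psi(h_e)$. They therefore define a bijection between the passages over the two ends of each corresponding arc of $X$. This makes the passages into a cover $\tilde X$ of $X$.

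This cover is abelian. Indeed, regard $\psi(b)$ as a real number in $(0,\delta)$, and put
\[
P=\{(a,t)\in A\times\R:t\equiv\psi(a)\bmod1\}\big/\langle(b,\psi(b))\rangle .
\]
Each element of $P$ crosses a given real lift of a window exactly once. So $P$ indexes the passages over each vertex of $X$, and each arc acts by a translation of $P$. Moving to the next passage along each wire defines an automorphism $\omega$ of $\tilde X$.

Outside the windows, we cover all wires by directed paths, apart from the following parts. If $\hat Y$ is infinite, we omit the unused cosets. If $\hat Y$ is finite, we omit the interval from each passage over $H'$ to the next passage. These parts contain at most $\varepsilon n/5$ vertices. The paths entering the windows are the tokens of $\tilde X$.

Realise the $i$th move in all relevant passages, using arcs at time $i\eta/(L+1)+O(k\delta)$ from the start of the window. Between moves, each token follows its wire. The moves occur in the correct order on every passage. We thus obtain disjoint directed cycles that together cover more than $(1-\varepsilon)n$ vertices. Each lifted swap can be changed to its other version, independently of all the others.

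\subsubsection*{Merging the cycles}
Call two of our cycles \emph{related} if they are joined by a chain of lifted swaps. By Lemma~\ref{lem:puzzle}, for each translate, all cycles through one component of $\tilde X$ are related. In particular, if a wire is covered just before and just after a passage, the two cycles concerned are related.

Every component $\tilde X_0$ contains a passage not lying over $H'$. Follow its wire to the next passage of the same translate, crossing any windows of other translates on the way. This shows that the cycles through $\tilde X_0$ and through $\omega(\tilde X_0)$ are related.

The region contains the closed walks spelled by $s^k$ for $s\in S^+$. So the elements $h_e$ and $b$ generate $A$, and hence the powers of $\omega$ permute the components of $\tilde X$ transitively. Therefore all cycles through the windows of one translate are related. If $\hat Y$ is infinite, translates with adjacent centres share a coset that is not unused. So in both cases all our cycles are related.

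Now choose the versions of the lifted swaps so as to minimise the number of cycles. If the two paths through some swap lay on different cycles, changing that swap would merge them. So the two paths through every swap lie on one cycle. As all the original cycles were related, there is now only one cycle. This is a contradiction.

\subsection{The limit is a line}
We again contradict the assumption on the gap. Eventually $W_b$ is a cycle or has at most two vertices, so it has a directed Hamiltonian cycle or is a single vertex. Let $\ell$ now denote its order. If $\ell=1$, then $D$ is Hamiltonian. If $\ell\to\infty$, follow the Hamiltonian cycle and leave each wire within $k+1$ steps before the point of entry. This covers almost all of every wire but one. So we may assume that $\ell\ge2$ is fixed.

Write $\langle b^k\rangle=\langle z\rangle$, of order $M$, where $z=b^{k'}$ and $k'$ is a fixed divisor of the order of $b$. Follow a directed path of length $\ell$ along the line $\hat X$. It is given by $x_0=1$ and $x_{j+1}=x_jb^{a_j}s_j$, with $0\le a_j<k'$. By minimality no $s_j$ lies in $\langle b\rangle$. So the image of this path runs once around a Hamiltonian cycle of $W_b$.

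Hence $x_\ell b^a=z^\vartheta$ in $G$, for some fixed $0\le a<k'$ and some $\vartheta$. The word $x_\ell b^a$ is central in $\hat G$ and moves the line, so it acts as a nontrivial translation. Consequently the lattice
\[
\mathcal L=\{(m,\,m\vartheta-pM):m,p\in\Z\},
\]
which has covolume $M$, eventually contains no given nonzero vector. Thus the length $\sigma$ of its shortest vector tends to infinity.

As in the study of products of directed cycles~\cite{CW}, we need a primitive vector. For fixed $c,c'>0$, every disc of radius $cM$ centred within $c'M$ of the origin eventually contains one. Indeed, the lattice lines parallel to a shortest vector are $M/\sigma$ apart. Those within $cM/2$ of the centre have indices in an interval of length $c\sigma$, at distance $O(\sigma)$ from zero. By the prime number theorem, one of these indices has prime absolute value. That line meets the disc in a segment of length at least $cM\ge2\sigma$. Of two consecutive lattice points on this segment, one is primitive.

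Put $\varepsilon'=\varepsilon/10$ and $c=\varepsilon'/(4\ell+8)$. Apply this fact to the box $[cM,2cM]\times[-\ell M+\varepsilon'M/2,\,-\ell M+\varepsilon'M]$. We obtain integers $m,p$ and a real number $\xi$ with
\[
\gcd(m,p+\ell)=1,\qquad\vartheta=pM/m+\xi,\qquad\ell+2\le\xi\le\varepsilon'M/m .
\]
Let $t_i=\lfloor iM/m\rfloor$. For $0\le j<\ell$ and $i\in\Z_m$, use the arc labelled $s_j$ that leaves $x_jz^{t_i-j}b^{a_j}$, and call $i$ its index. Join the head of each such arc to the next tail along its wire.

On the $j$th wire, for $1\le j<\ell$, the arc of index $i$ arrives just after the arc of index $i$ leaves. So it is followed by the arc of index $i+1$. On the wire $\langle b\rangle$, it arrives at most $(\xi+2)k'$ steps after the arc of index $i+p$ leaves, and it is followed by the arc of index $i+p+1$. One round therefore adds $p+\ell$ to the index, and we obtain a single cycle. It misses at most $m(\ell+\xi+2)k'\le2\varepsilon'Mk'<\varepsilon n$ vertices.

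\subsection{The limit is finite}
Now $\hat G$ has a central infinite cyclic subgroup of finite index. By the transfer, there is a surjection $\varphi\colon\hat G\to\Z$ with finite kernel $H$. We call $\varphi$ the \emph{height}, and choose its sign so that $\varphi(b)>0$. Every generator has positive height. Otherwise some nonempty positive word would lie in $H$, and a power of it would be trivial.

As $\hat G$ is finitely presented, $G$ is eventually a quotient of $\hat G$ by a normal subgroup that meets $H$ trivially. Such a subgroup is generated by a central element $\zeta$. Put $m=\varphi(\zeta)>0$. Then $n=m|H|$ and $m\to\infty$.

Choose $b$ afresh, to have maximum height. Let $X$ be the wire digraph of $\hat G$ with respect to $b$, and let $h=|H|\varphi(b)$ be its order. If $h=1$, then $D$ is Hamiltonian. Otherwise the underlying graph of $X$, being vertex-transitive, is an edge, a cycle, or a graph to which Theorem~\ref{thm:wilson} applies. Each arc of $X$ is available at a periodic set of heights. So any fixed sequence of moves on $X$ can be realised by disjoint paths within a bounded range of heights.

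\begin{lemma}\label{lem:unlayered}
If some $a\in S$ has $\varphi(a)<\varphi(b)$, then $D$ has bounded perimeter gap.
\end{lemma}

\begin{proof}
Following Rankin~\cite{Rankin}, put $c=ab^{-1}$. Choose $t$ left cosets of $\langle c\rangle$ in $\hat G$, where $t=1$ if $\langle c\rangle=\hat G$ and $t=2$ otherwise. In the first case $S=\{a,b\}$ and $X$ is a directed cycle.

Let the vertices in these cosets leave by $a$, and let all other vertices leave by $b$. Since $xa=(xc)b$, this partitions $\hat G$ into two-way infinite paths of increasing height. Each chosen coset has exactly one element with height in $(-\varphi(b),-\varphi(a)]$. So it reduces by one the number of arcs that cross a given height. Hence there are $h-t$ paths.

Restrict these paths to heights in $[0,m-L]$, where $L$ is a large constant. They begin on distinct wires and end on distinct wires. Ordered by the heights of their tails, their $a$-steps form a sequence of moves on $X$ with $t$ vacancies. Indeed, before a step from $x$ to $xa$, the target wire has been vacated at $xc$, which is lower than $x$. It remains to use the last $L$ heights to send each token to the $\zeta$-translate of the start of the next path, in some cyclic order.

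If $X$ is an edge, there is only one token. If Theorem~\ref{thm:wilson} applies, then $t=2$ and every arrangement is reachable. If $X$ is a cycle, moves preserve the cyclic order of the tokens, and every arrangement in that cyclic order is reachable. This suffices when $\zeta$ acts as a rotation. Since $\zeta$ commutes with a transitive group, it can act as a reflection only if $h\le4$ and $X$ is not a directed cycle. Then $t=2$, so there are at most two tokens, and again we are done. The resulting cycle misses at most $L|H|$ vertices.
\end{proof}

We may therefore assume that every generator has height $1$. Then $D$ is cyclically layered, with $m$ layers of size $h=|H|$. Every cycle length is divisible by $m$.

\begin{lemma}\label{lem:layered}
Eventually $D$ has a directed cycle of length at least $(h-1)m$. If $H$ is nilpotent or $h\le11$, then $D$ is eventually Hamiltonian.
\end{lemma}

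\begin{proof}
Identify $x\in H$ with its wire. The arc labelled $s$ takes $xb^j$ to $xc\,b^{j+1}$, where $c=b^jsb^{-j-1}$. The set $\mathcal C$ of these elements $c$ generates $H$, and each of them is available at a periodic set of heights.

Besides single moves, we may perform a \emph{flip}, in which all tokens in a coset $x\langle c\rangle$ move simultaneously by right multiplication by $c$. In particular, we can multiply the positions of all tokens on the right by any element of $H$. In $G$ we have $b^m\in H$, so passing once around the $m$ layers is itself such a multiplication, and we can cancel it. Thus, for large $m$, any permutation produced by moves and flips is the first-return map of a system of disjoint paths around $D$.

With one vacancy we can produce an $(h-1)$-cycle. This is clear if $X$ is an edge or a cycle. Otherwise apply Theorem~\ref{thm:wilson}. An $(h-1)$-cycle is an even permutation when $h$ is even, while a regular graph of odd order and positive degree is not bipartite. This proves the first statement.

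For the second, we need an $h$-cycle in the group $\Gamma$ generated by the flips. Call the $H$-conjugates of elements of $\mathcal C$ \emph{good}. Since $\Gamma$ contains all right multiplications, it contains the flips of all good elements.

Suppose $H$ is nilpotent. We argue in the spirit of Witte~\cite{Witte}. We claim that if $H_1\le H$ is generated by good elements, then the flips supported on $H_1$ generate a group containing a cycle through all of $H_1$. Use induction on $|H_1|$. Take a minimal generating set $c_1,\dots,c_q$ of good elements, and let $H_2$ be the normal closure of $c_1,\dots,c_{q-1}$ in $H_1$. By nilpotency, $H_2$ is a proper subgroup. It is generated by good elements, and $H_1/H_2$ is cyclic.

Right multiplication by $c_q$ permutes the cosets of $H_2$ cyclically. Its first-return map on $H_2$ is right multiplication by an element of $H_2$, and so is a product of flips supported on $H_2$. By induction, we can compose with further such flips to make this return map a single cycle. The claim follows.

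The only non-nilpotent groups of order at most $11$ are the dihedral groups of orders $6$ and $10$. In each of them $\mathcal C$ contains a reflection, whose conjugates generate $H$. The corresponding flips are transpositions that form a connected graph. So $\Gamma$ is the full symmetric group.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
In our sequence of counterexamples, $\hat X$ cannot be infinite, by the two preceding cases. By Lemma~\ref{lem:unlayered}, the digraphs are cyclically layered. Their perimeter gap is positive and divisible by $m$. By Lemma~\ref{lem:layered}, it eventually equals $m=n/h$, where $h\ge12$ and $H$ is not nilpotent. As the gap exceeds $\varepsilon n$, we also have $h<1/\varepsilon$. So these digraphs satisfy the conclusion of the theorem, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
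Pass to a minimal generating subset and apply Theorem~\ref{thm:structure} with $\varepsilon=1/12$. No integer $h$ satisfies $12\le h<12$, so the perimeter gap is at most $n/12$.
\end{proof}

\end{document}
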